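\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\barQ}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ad}{{\operatorname{ad}}}
\newcommand{\der}{{\operatorname{der}}}
\newcommand{\sco}{{\operatorname{SC}}}
\newcommand{\geo}{{\operatorname{geo}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Dmod}{Dmod}
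\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Shimura varieties as moduli of motives]{Shimura varieties of pre-abelian type as moduli of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Deligne \cite{del79} chose the axioms for a Shimura datum $(G,X)$ so that $\Sh(G,X)$ parametrizes Hodge structures. He hoped that, when the weight is rational, these would be the realizations of a family of motives. This picture led Langlands \cite{lang} to the Taniyama group and to his conjecture on the conjugates of Shimura varieties. Borovoi \cite{borovoi} and Milne \cite{milne83} proved that conjecture without producing the motives. The cocycles of Sempliner and Taylor \cite{st} are likewise designed to describe the action of $\Aut(\C)$ by group theory alone. Here we return to the motives.

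So far they have been available only for data of abelian type, where Milne \cite{milne94} found them in the category generated by abelian varieties. No other Shimura variety can be reached in that way, and it has not been known whether any other is a moduli variety of motives. (See the introduction to \cite{milne13}.) A datum can fail to be of abelian type for two reasons. Its adjoint group may have a factor of type $E_6$, $E_7$ or mixed type $D$. Or its adjoint datum may be of abelian type, in which case it is said to be of {\em pre-abelian type}, while its derived group is too large a cover. We will remove the second restriction. We will also reduce the first to a statement about complex local systems.

We use Andr\'e's motives \cite{andre}. We make the usual assumption on the centre, which we call {\em cuspidality}: $Z(G)^0$ has the same split rank over $\Q$ as over $\R$.

\begin{thm}\label{main}
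Suppose that $(G,X)$ is cuspidal and of pre-abelian type, with reflex field $E$. Then the standard variations of Hodge structure on $\Sh(G,X)$ are the realizations of a family of motives with $G$-structure. The Shimura variety is the moduli variety of these motives with level structure, and conjugation of motives by $\Aut(\C/E)$ defines its canonical model. Every Hodge class on these motives is motivated.
\end{thm}

The basic new case is that in which $G^\der$ is simply connected and $G^\der(\R)$ is a product of compact groups and of groups $\operatorname{Spin}^*(2n)$ with $n\geq 5$. (See section 2.3 of \cite{del79} and example 7.7.3 of \cite{my}.) At a general point the half-spin Hodge structures are not those of any motive built from abelian varieties. They include the variations of Calabi--Yau type that Gross \cite{gross} attached to the tube domains of this series. For $n=6$ the Hodge numbers are $(1,15,15,1)$. (See also \cite{fl}.)

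The proof has two steps. In the first we show that the underlying complex local systems are of geometric origin. We restrict them to a generic curve and apply the geometric Langlands correspondence. Our model is F{\ae}rgeman's proof \cite{faerg} that rigid local systems on curves are motivic, from which we take the device of spectrally decomposing a delta sheaf. Our local systems are not rigid on the curve. Instead we isolate them in the support of a perfect complex manufactured from the adjoint local system. Patrikis \cite{pat2} had earlier used Hecke eigensheaves to lift certain rigid local systems through central extensions.

This step gives no control of the motives in the fibres. They come multiplied by unknown motives, and the motivic Galois group $\cG$ is not known to be connected, so even an ambiguity of finite order matters. The second step supplies that control, and it applies to all Shimura data. The group $\cG$ acts on parallel transport in any local system of geometric origin. For points $s,t$ in one component of $X$ this gives a canonical morphism $c(s,t):\cG\to G^\sco$. If $t$ is special, complex multiplication provides a homomorphism $\rho_t:\cG\to G$, and we set
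\[ \rho_s=c(s,t)\rho_t. \]
The main point is that $\rho_s$ is independent of $t$. We prove this by joining any two special points by a chain of Shimura varieties of type $A_1$, after a totally real base change. The use of such subvarieties goes back to Piatetski-Shapiro, and to \cite{borovoi} and \cite{milne83}.

We do not settle Deligne's problem for types $E_6$, $E_7$ and mixed $D$. For these we prove that it follows from the geometric origin of the adjoint local systems, and hence from Simpson's conjecture \cite{simpson} on rigid local systems. Nor do we show that the motivated projectors defining our motives are algebraic.

Section \ref{summary} contains precise statements, with applications to Galois representations and to a question of Serre. Section \ref{background} collects background and constructs the chains of tori. Section \ref{families} treats the action of $\cG$ on paths. The first step of the proof is in section \ref{origin}, and the second in sections \ref{construction} and \ref{galois}.

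\section{Summary of results}\label{summary}

\subsection{Geometric local systems}

Let $S$ be a smooth complex variety. A {\em basic family} on $S$ is a finite direct sum of local systems $R^if_*\Q(j)$, with $f:Y\to S$ smooth and projective. We call a rational (resp. complex) local system on $S$ {\em geometric} if its pullback along some smooth surjection $S'\to S$ is a direct summand of a basic family (resp. of its complexification). We call it {\em generically geometric} if it is geometric on a dense open subset. The latter is the usual notion of geometric origin, as one sees by taking a multisection of $S'$ and pushing forward.

Geometric local systems are stable under sums, tensor products, duals, subquotients and pullback. A rational local system is geometric if and only if its complexification is.

Suppose that $(G,X)$ is a Shimura datum, that $X^+$ is a component of $X$, and that $\Gamma$ is a torsion free arithmetic subgroup of $G^\sco(\Q)$. A representation $V$ of $G^\sco$ gives a local system $\bV_\Gamma$ on the variety $S_\Gamma=\Gamma\backslash X^+$. If $F$ is a totally real number field, we put $G^F=\Res_{F/\Q}G^\ad_F$. We let $(G^F,X^F)$ be the datum for which $X^F$ contains the diagonal image of $X$.

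We will call $(G,X)$ {\em geometric} if, for every $F$, the local system attached to the adjoint representation of $G^F$ is generically geometric. The choices of component and arithmetic group play no role in this condition.

\begin{thm}\label{geom}
\begin{enumerate}
\item Every datum of pre-abelian type is geometric.
\item If $(G,X)$ is geometric, then $\bV_\Gamma$ is geometric for every representation $V$ of $G^\sco$.
\item Products and subdata of geometric data are geometric. If $(G,X)$ is geometric, so is $(G^F,X^F)$.
\end{enumerate}
\end{thm}

A simple datum which is not of pre-abelian type has real rank at least two, so its local systems are rigid by Margulis' theorem. Thus Simpson's conjecture, in its form for quasi-projective varieties, predicts that every datum is geometric.

\subsection{Motives}

Write $\Mot(\C)$ for Andr\'e's category of motives over $\C$, and $\cG$ for its Tannakian group with respect to the Betti realization. Write $h:\bS\to\cG_\R$ for the homomorphism giving the Hodge structures.

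A {\em family of motives} on $S$ is a rational local system with a representation of $\cG$ on each fibre, subject to the following condition. After pullback along some smooth surjection it has the form $\bW_1/\bW_2$, where $\bW_2\subset\bW_1$ are sub-local systems of a basic family whose fibres are stable under $\cG$. A morphism of families is a map of local systems which is equivariant on every fibre.

Suppose that $(G,X)$ is cuspidal, and write $h_s:\bS\to G_\R$ for the homomorphism corresponding to $s\in X$. If $t\in X$ is special, complex multiplication gives a homomorphism $\rho_t:\cG\to G$. (See section \ref{motives}.) If $U\subset G(\A^\infty)$ is a neat open compact subgroup and $V\in\Rep(G)$, we have the local system
\[ \bV_U=G(\Q)\backslash(V\times X\times G(\A^\infty)/U) \]
on $\Sh_U(G,X)$.

\begin{thm}\label{rho}
Suppose that $(G,X)$ is cuspidal and geometric. The $\rho_t$ extend uniquely to a collection of homomorphisms $\rho_s:\cG\to G$, for $s\in X$, which is equivariant for $G(\Q)$ and makes every $\bV_U$ a family of motives. Moreover:
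\begin{enumerate}
\item If $\phi$ is a morphism of cuspidal geometric data, then $\rho_{\phi(s)}=\phi\circ\rho_s$.
\item We have $\rho_s\circ h=h_s$, and the image of $\rho_s$ is the Mumford--Tate group of $h_s$.
\item For a datum of Hodge type, $\rho_s$ is the action of $\cG$ on the first homology of the abelian variety attached to $s$.
\end{enumerate}
\end{thm}

Thus $s$ gives an exact tensor functor $M_s:\Rep(G)\to\Mot(\C)$. Let $\cM$ be the full Tannakian subcategory generated by all the $M_s(V)$, for all cuspidal geometric data. It contains the motives of abelian varieties.

We say that an exact tensor functor $M:\Rep(G)\to\cM$ has {\em type $X$} if its Hodge realization is isomorphic to $V\mapsto(V,h_s)$ for some $s\in X$. A {\em level structure} on $M$ is an isomorphism $\eta$ of tensor functors from $V\mapsto V\otimes\A^\infty$ to the adelic realization of $M$. A point
\[ x=[s,g]\in G(\Q)\backslash(X\times G(\A^\infty))=\Sh(G,X)(\C) \]
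gives a pair $(M_x,\eta_x)=(M_s,g)$, which is well defined up to unique isomorphism.

\begin{thm}\label{moduli}
Suppose that $(G,X)$ is cuspidal and geometric, with reflex field $E$.
\begin{enumerate}
\item The Hodge realization is fully faithful on $\cM$.
\item The map $x\mapsto(M_x,\eta_x)$ is a bijection from $\Sh(G,X)(\C)$ to the set of isomorphism classes of functors of type $X$ with level structure.
\item Let $S$ be smooth and connected, and let $\mathbb M$ be an exact tensor functor from $\Rep(G)$ to families of motives on $S$. Suppose that the fibre of $\mathbb M$ at a point $s_0$ has type $X$, and is given a $\pi_1(S,s_0)$-stable $U$-orbit of level structures. Then these data are pulled back from $V\mapsto\bV_U$ along a unique morphism $S\to\Sh_U(G,X)$.
\item If $\sigma\in\Aut(\C/E)$ and $x\in\Sh(G,X)(\C)$, then
\[ \sigma(M_x,\eta_x)\cong(M_{\sigma x},\eta_{\sigma x}), \]
where $\sigma x$ is defined by the canonical model.
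\end{enumerate}
\end{thm}

These three theorems together give theorem \ref{main}. The first of the following consequences verifies the Fontaine--Mazur conjecture for the Galois representations carried by the points of such a Shimura variety.

\begin{cor}\label{fm}
Suppose that $(G,X)$ is cuspidal and geometric, for instance cuspidal of pre-abelian type. Suppose that $K\supset E$ is a number field, that $x\in\Sh_U(G,X)(K)$ and that $V\in\Rep(G)$. Then there is a motive over $K$ whose adelic realization is the representation of $\Gal(\barQ/K)$ on the stalk of $\bV_U\otimes\A^\infty$ at $x$.
\end{cor}

Serre asked whether the derived group of the connected motivic Galois group is simply connected. (See section 8 of \cite{serre}, and section 4.3 of \cite{pat1}.) For the quotient defined by abelian varieties this fails, precisely because of the groups $\operatorname{Spin}^*(2n)$. Our motives supply the missing covers.

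\begin{cor}\label{serre}
Let $A$ be a complex abelian variety with Mumford--Tate group $G$. Then $\cG\to G^\ad$ factors through a surjection from $\cG$ onto a connected reductive group with derived group $G^\sco$.
\end{cor}

\section{Algebraic background}\label{background}

\subsection{Notations}

Varieties will be quasi-projective, and over $\C$ unless another field is named. Reductive groups will be connected. If $G$ is reductive, then $G^\ad$ is its adjoint group and $G^\sco$ the simply connected cover of its derived group $G^\der$. We write $\Rep(G)$ for the category of finite dimensional representations over $\Q$, and $\bS$ for $\Res_{\C/\R}\G_m$.

Shimura data satisfy axioms 2.1.1.1--2.1.1.3 of \cite{del79}, and we allow $G$ to be a torus. Holomorphic maps from smooth varieties to the quotients $S_\Gamma$ are algebraic, by \cite{borel}. We will use this without comment.

Suppose that $(G,X)$ is cuspidal. Then its weight is rational and each $\bV_U$ is a sum of polarizable variations of Hodge structure. The map $\Sh(G,X)\to\Sh_U(G,X)$ is a $U$-torsor, defined over the reflex field, and $\bV_U\otimes\A^\infty$ is the associated \'etale sheaf. Any subdatum $(H,Y)$ is again cuspidal. (The image of $Z(H)^0$ in $G^\ad$ is fixed by a Cartan involution, and so is compact over $\R$.)

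\subsection{Motives}\label{motives}

We need the following facts from \cite{andre}. The category $\Mot(K)$ is semisimple Tannakian for every subfield $K$ of $\C$. It satisfies descent for finite Galois extensions, and $\Mot(\barQ)\to\Mot(\C)$ is fully faithful. An element $\sigma\in\Aut(\C)$ gives a tensor autoequivalence $M\mapsto\sigma M$ of $\Mot(\C)$, together with an identification of the adelic realizations of $M$ and $\sigma M$. Finally, Hodge classes on abelian varieties are motivated.

By the last fact, the motives generated by CM abelian varieties form a category equivalent to that of polarizable Hodge structures with commutative Mumford--Tate group. This gives a quotient
\[ \cG\longrightarrow\cS, \]
where $\cS$ is the Serre protorus. The image of $h(\bS(\R))$ lies in no proper closed $\Q$-subscheme of $\cS$. If $t$ is a special point of a cuspidal datum $(G,X)$, there is a unique homomorphism $\rho_t:\cG\to\cS\to G$ with $\rho_t\circ h=h_t$.

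For a cuspidal datum in which $G$ is a torus, this defines the pairs $(M_x,\eta_x)$. In that case part (4) of theorem \ref{moduli} is the reciprocity law of Shimura and Taniyama for CM motives. (See \cite{del82} and section 3 of \cite{milne94}. These references use absolute Hodge cycles, which on abelian varieties are the same as motivated cycles.) We choose the sign in the definition of canonical models accordingly.

\subsection{Chains of tori}

Let $F$ be a totally real field, let $L/F$ be a totally imaginary quadratic extension with non-trivial automorphism $\iota$, and let $H/F$ be semisimple and simply connected. We will call a maximal $F$-torus of $H$ {\em adapted} if it splits over $L$ and $\iota$ acts on its characters by $-1$.

\begin{lem}\label{chain}
Any two adapted tori $T$ and $T'$ are the ends of a sequence $T=T_0,\dots,T_r=T'$ of adapted tori with the following property. For each $i\geq1$ there is a reductive $F$-subgroup $M_i$ containing $T_{i-1}$ and $T_i$, such that $M_i^\der$ is a form of $SL_2$.
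\end{lem}

\begin{proof}
Let $\cB$ be the variety of Borel subgroups of the split group $H_L$. Let $\Omega\subset\Res_{L/F}\cB$ be the open subvariety on which $B$ is opposite to $\iota B$. Choose Borel subgroups $B\supset T_L$ and $B'\supset T'_L$. Both lie in $\Omega(F)$.

For any $B_1\in\Omega(F)$ the torus $B_1\cap\iota B_1$ is defined over $F$ and split over $L$. Identify it with the abstract Cartan group by means of $B_1$. Then $\iota$ acts on its characters as the product of the long Weyl element $w_0$ and the action of $\iota$ on the based root datum. This does not depend on $B_1$, and it is $-1$ for $B_1=B$. So all these tori are adapted.

Fix a reduced expression $w_0=s_1\cdots s_N$. If $B''$ is opposite to $B$, there is a unique sequence $B=B_0,\dots,B_N=B''$ with $B_{i-1}$ and $B_i$ in relative position $s_i$. The map $B''\mapsto B_i$ sends the big cell onto a Schubert cell, whose closure is irreducible and contains $B$. Hence the condition $B_i\in\Omega$ holds on a non-empty open subset of $\Res_{L/F}\cB$. The same applies with $B'$ in place of $B$. As $\Res_{L/F}\cB$ is a rational variety, some $B''\in\cB(L)$ satisfies all these conditions.

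We obtain a sequence $B=B_0,\dots,B_r=B'$ in $\Omega(F)$ in which $B_{i-1}$ and $B_i$ lie in a parabolic subgroup $P_i$ of semisimple rank one. Put $T_i=B_i\cap\iota B_i$ and $M_i=P_i\cap\iota P_i$. Because $T_i$ is adapted, $\iota P_i$ is opposite to $P_i$. So $M_i$ is a Levi subgroup of $P_i$ defined over $F$, and it contains $T_{i-1}$ and $T_i$. Its derived group is simply connected because $H$ is.
\end{proof}

\section{Generalities on families of motives}\label{families}

Families of motives are stable under sums, tensor products, duals, pullback and equivariant subquotients. Every motive gives a constant family. Basic families are semisimple as local systems, by theorem 4.2.6 of \cite{del71a}, so the local system underlying any family is geometric. The first two parts of the next lemma are a form of Andr\'e's deformation theorem.

\begin{lem}\label{deform}
Suppose that $\bV$ and $\bV'$ are families of motives on a smooth connected variety $S$.
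\begin{enumerate}
\item If $R$ is a $\Q$-algebra, $a\in\cG(R)$ and $v$ is a horizontal section of $\bV\otimes R$, then $s\mapsto av_s$ is horizontal.
\item A map of local systems $\bV\to\bV'$ which is $\cG$-equivariant at one point is a morphism of families.
\item If $\sigma\in\Aut(\C)$, there is a family $\sigma\bV$ on $\sigma S$ whose fibre at $\sigma s$ is $\sigma(\bV_s)$, and for which $(\sigma\bV)\otimes\A^\infty=\sigma(\bV\otimes\A^\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part may be checked after a smooth surjection. By semisimplicity a horizontal section of $\bW_1/\bW_2$ lifts to one of $\bW_1$. So we may assume that $\bV=R^if_*\Q$ with $f:Y\to S$ smooth and projective. Let $\overline Y$ be a smooth projective compactification of $Y$. By theorem 4.1.1 of \cite{del71a}, the section $v$ comes from a class $\overline v\in H^i(\overline Y,R)$. Restriction to a fibre is a morphism of motives, so $av_s$ is the restriction of $a\overline v$. This is horizontal.

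For the second part apply the first to $\Hom(\bV,\bV')$. A horizontal section which vanishes at one point is zero.

For the third part, note that $\bV$ has a monodromy invariant lattice, so that $\bV\otimes\A^\infty$ is an \'etale sheaf. We must see that the Betti realizations of the $\sigma(\bV_s)$ are locally constant inside $\sigma(\bV\otimes\A^\infty)$. This too may be checked after a smooth surjection. It is clear for a basic family $\bH$. If $\bW\subset\bH$ is a subfamily, the $\sigma(\bW_s)$ are rational subspaces of the fibres of $\sigma\bH$ whose adelic spans are locally constant. So they form a subfamily of $\sigma\bH$. Now pass to quotients.
\end{proof}

If $\gamma$ is a path from $t$ to $s$, we also write $\gamma$ for parallel transport along it.

\begin{lem}\label{paths}
Let $\gamma$ be a path from $t$ to $s$ in a smooth variety $S$, and let $a\in\cG(R)$. For every geometric rational local system $\bV$ on $S$ one can define an isomorphism
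\[ \gamma^a:\bV_t\otimes R\longrightarrow\bV_s\otimes R, \]
functorially in $R$, with the following properties.
\begin{enumerate}
\item It depends only on the homotopy class of $\gamma$, and $(\gamma_1\gamma_2)^a=\gamma_1^a\gamma_2^a$.
\item It commutes with all maps of local systems, with tensor products, and with pullback along morphisms of smooth varieties.
\item If $\bV$ underlies a family of motives, then $\gamma^a=a\circ\gamma\circ a^{-1}$.
\item If $\bV$ underlies a sum of polarizable variations of Hodge structure, then $\gamma^{h(z)}=h_s(z)\circ\gamma\circ h_t(z)^{-1}$ for all $z\in\bS(\R)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a family of motives take (3) as the definition. Suppose that $\phi$ is any map between the local systems underlying two families. By lemma \ref{deform} the map $a^{-1}\phi a$ is horizontal, and so
\begin{equation}\label{commute}
\phi_s\circ(a\gamma a^{-1})=a(a^{-1}\phi_sa)\gamma a^{-1}=a\gamma(a^{-1}\phi_ta)a^{-1}=(a\gamma a^{-1})\circ\phi_t.
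\end{equation}
Thus $\gamma^a$ preserves each direct summand of a basic family, and its restriction depends only on the summand as a local system. Properties (1)--(3) hold for such summands.

For (4), give a basic family $\bH$ its natural variation of Hodge structure and let $\phi:\bV\to\bH$ be an embedding of local systems. By the theorem of the fixed part (theorem 7.22 of \cite{schmid}) the section $s\mapsto h_s(z)^{-1}\phi_sh_s(z)$ is horizontal. The calculation (\ref{commute}) then shows that $\phi$ intertwines $h_s(z)\gamma h_t(z)^{-1}$ on $\bV$ with $\gamma^{h(z)}$ on $\bH$.

In general choose a smooth surjection $S'\to S$ over which $\bV$ is a summand of a basic family. It has local analytic sections. Cut $\gamma$ into pieces which lift to $S'$, and compose the maps attached to the lifts. Two lifts of one piece, to possibly different $S'$ and $S''$, define a path in $S'\times_SS''$. So by (2) the result is independent of all choices. Homotopy invariance follows on subdividing a homotopy, and the other properties can be checked piece by piece.
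\end{proof}

\section{Geometric origin}\label{origin}

\subsection{The case of curves}

For a variety $Z$, let $D^\geo(Z)$ be the thick subcategory of $D^b_c(Z,\C)$ generated by the $Rf_*\C_Y$, with $Y$ smooth and $f:Y\to Z$ projective. It is stable under Verdier duality. By resolution of singularities and induction on dimension, it is also generated by the $Rf_!\C_Y$ for arbitrary $f:Y\to Z$. So it is stable under $f^*$, $Rf_!$ and $\otimes$, and hence under $f^!$ and $Rf_*$.

We call a complex on an algebraic stack {\em geometric} if its pullback to every variety $Z$ lies in $D^\geo(Z)$. We use the Riemann--Hilbert correspondence to regard such complexes as D-modules.

\begin{lem}\label{dgeo}
For an irreducible complex local system $V$ on a smooth connected curve $C$ the following are equivalent:
\begin{enumerate}
\item $V$ is generically geometric;
\item $V\in D^\geo(C)$;
\item $V$ is a subquotient of a cohomology sheaf of an object of $D^\geo(C)$.
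\end{enumerate}
\end{lem}

\begin{proof}
If (1) holds, then on a dense open subset $V$ is a summand of some $R^if_*\C$ with $f$ smooth and projective. By Deligne's degeneration theorem it is there a summand of $Rf_*\C[i]$. As skyscraper sheaves lie in $D^\geo(C)$, we get (2). Clearly (2) implies (3). If (3) holds, then on a small enough open subset $V$ is a constituent of a cohomology sheaf of one of the generators. Generic smoothness and semisimplicity now give (1).
\end{proof}

Now let $C$ be projective. Write $\Bun$ for the stack of rank $n$ vector bundles on $C$, and $\LS$ for the derived stack of rank $n$ flat bundles. Let $\cE\in\QCoh(\LS)\otimes\Dmod(C)$ be the universal flat bundle. Modifications of length one define the Hecke functors
\[ H^\pm:\Dmod(\Bun)\longrightarrow\Dmod(\Bun\times C). \]
They are given by pullback and pushforward along representable morphisms of finite type, so they preserve geometric complexes. We quote two results from the geometric Langlands correspondence.

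\begin{enumerate}[(A)]
\item There is a continuous action $\star$ of $\QCoh(\LS)$ on $\Dmod(\Bun)$ under which $\cE$ and $\cE^\vee$ act, up to shift, as $H^+$ and $H^-$. (This is due to Drinfeld and Gaitsgory. See corollary 4.5.5 of \cite{gaits}.)
\item If $V\in\LS(\C)$ is irreducible, there is a non-zero holonomic $\cA_V\in\Dmod(\Bun)$ such that $P\star\cA_V\cong P|_V\otimes\cA_V$ for all $P\in\QCoh(\LS)$. (It corresponds to the skyscraper at $V$ under the equivalence of \cite{glc}. For holonomicity see \cite{agkrrv}. These eigensheaves go back to \cite{fgv}.)
\end{enumerate}

We will say that a complex local system $V$ is {\em admissible} if
\begin{itemize}
\item it is irreducible,
\item the Zariski closure of its monodromy is connected and semisimple,
\item and $\End V$ is multiplicity free and generically geometric.
\end{itemize}

\begin{lem}\label{curve}
An admissible local system $V$ on a smooth connected projective curve $C$ is generically geometric.
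\end{lem}

\begin{proof}
We may assume that the rank $n$ of $V$ exceeds $1$, so that $C$ has genus at least $2$. Call a perfect complex $P$ on $\LS$ {\em good} if $P\star(-)$ preserves geometric complexes. Tensor products and direct summands of good complexes are good, and hence so are their symmetric powers. If $W$ is a local system in $D^\geo(C)$, then
\[ R\Gamma(C,W\otimes\cE^{\otimes p}\otimes(\cE^\vee)^{\otimes q}) \]
is good. Indeed by (A) it acts by applying Hecke functors, restricting to the diagonal of $C^{p+q}$, tensoring with $W$ and integrating over $C$.

We first find a good complex with finite support containing $V$. Write $\End V=W_1\oplus\dots\oplus W_r$ with the $W_i$ irreducible and distinct. Consider the good complexes
\[ P_0=R\Gamma(C,\det\cE)\quad\text{and}\quad P_i=R\Gamma(C,W_i^\vee\otimes\End\cE)\quad(1\leq i\leq r). \]
The fibres of $P_i$ have constant Euler characteristic $-N_i<0$. Set
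\[ P=\bigotimes_{i=0}^r\Sym^{N_i+1}P_i. \]
If a fibre of $P_i$ has $H^0=H^2=(0)$, the corresponding fibre of $\Sym^{N_i+1}P_i$ is a shift of $\wedge^{N_i+1}H^1=(0)$. Otherwise it is non-zero. Thus $V'\in\LS(\C)$ lies in the support of $P$ exactly when $\det V'$ is trivial and every $W_i$ is a subobject or a quotient of $\End V'$. In particular $V$ does.

For any such $V'$, a comparison of ranks shows that $\End V'$ has semisimplification $\End V$. This contains the trivial local system only once, so $V'$ is irreducible and $\End V'\cong\End V$. Let $H\subset PGL_n$ be the Zariski closure of the projective monodromy of $V$. The adjoint representation of $PGL_n$ is faithful, so the projective monodromy of $V'$ is the composite of that of $V$ with an algebraic homomorphism $H\to PGL_n$. As $H$ is connected and semisimple, there are finitely many of these up to conjugacy. Each projective representation of $\pi_1(C)$ has finitely many lifts to $SL_n$. So the support of $P$ consists of finitely many irreducible local systems. Let $P'$ be the direct summand of $P$ supported at $V$. It is good, and $P'|_V\neq0$.

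Choose $b\in\Bun(\C)$ with $b^!\cA_V\neq0$, and set $\delta=b_!\C$. Then $\cF=P'\star\delta$ is geometric. It is non-zero, because by (B)
\[ R\Hom(\cF,\cA_V)=R\Hom(\delta,(P')^\vee\star\cA_V)=(P'|_V)^\vee\otimes b^!\cA_V\neq0. \]
For $y\in C$ the complex $\cF$ is a summand of $\cE_y^\vee\star\cE_y\star\cF$, so $H^+\cF\neq0$. Choose $b'\in\Bun(\C)$ such that the $!$-restriction $\cK$ of $H^+\cF$ to $\{b'\}\times C$ is non-zero. We have $\cK\in D^\geo(C)$.

Finally let $j:\operatorname{Spec}\C\to\LS$ be the point $V$. The stack $\LS$ is quasi-smooth, so $P'$ has bounded coherent cohomology. It is therefore built by finitely many extensions from shifts of coherent sheaves on the residual gerbe $B\G_m$ at $V$. Hence it lies in the thick subcategory generated by $j_*\C$. By the projection formula $j_*\C\otimes\cE\cong j_*\C\boxtimes V$. It follows from (A) that $\cK$ lies in the thick subcategory of $\Dmod(C)$ generated by the objects $N\otimes V$, with $N$ a complex of vector spaces. So every simple subquotient of its cohomology is $V$. As $\cK$ is non-zero and holonomic, lemma \ref{dgeo} finishes the proof.
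\end{proof}

\subsection{The case of higher dimension}

\begin{lem}\label{higher}
Suppose that $S$ is a smooth connected open subset of a projective variety, with complement of codimension at least $2$. Then every admissible local system $V$ on $S$ is generically geometric.
\end{lem}

\begin{proof}
Fix a projective embedding of the compactification. Choose a countable algebraically closed field $k\subset\C$ over which it is defined, together with $S$ and a dense open subset on which $\End V$ is geometric. Let $\cC_0\to B_0$ be the family of those linear sections which are smooth curves contained in $S$. Here $B_0$ is dense and open in a Grassmannian. The map $\cC_0\times_{B_0}\cC_0\to S\times S$ is dominant, since the variety of linear spaces marked with two distinct points of $S$ is irreducible.

Take a point of $B_0(\C)$ which is generic over $k$, and let $C$ be the corresponding curve. By the Lefschetz theorem (see part II of \cite{gm}) the map $\pi_1(C)\to\pi_1(S)$ is surjective. So $V|_C$ is admissible. By lemma \ref{curve} it occurs in the cohomology of a smooth projective family over a dense open subset of $C$.

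Spread out this family over $k$ and then extend scalars to $\C$. We obtain
\begin{itemize}
\item a smooth connected variety $B$ dominating $B_0$,
\item an open subset $\cC\subset\cC_0\times_{B_0}B$ whose complement is finite \'etale over $B$,
\item and a complexified basic family $\bH$ on $\cC$,
\end{itemize}
such that $q^*V$ embeds in $\bH$ on one fibre of $\pi:\cC\to B$. Here $q:\cC\to S$ is the projection.

The map $\pi$ is a topological fibre bundle, and $q^*V$ is irreducible on its fibres. So $N=\pi_*\Hom(q^*V,\bH)$ is a non-zero local system, and $q^*V\otimes\pi^*N$ is a summand of $\bH$. The trivial local system is a summand of $N\otimes N^\vee$. Hence $q_1^*V\otimes q_2^*V^\vee$ is geometric on $\cC\times_B\cC$, where $q_1$ and $q_2$ are the two maps to $S$.

As $(q_1,q_2)$ is dominant, a general fibre of $q_2$ has a non-empty open subset on which $q_1$ is smooth. There $q_2^*V$ is constant, and so $q_1^*V$ is geometric.
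\end{proof}

\subsection{The case of Shimura varieties}

\begin{proof}[Proof of theorem \ref{geom}]
For the first part choose a datum of Hodge type with the same adjoint datum as $(G,X)$, and with group $G_1\subset GSp(W)$. Take the identity component of the subgroup of $\Res_{F/\Q}G_{1,F}$ on which the multiplier lies in $\G_m$. It embeds in $GSp(W\otimes F)$, for the trace of the symplectic form, and defines a datum of Hodge type with adjoint datum $(G^F,X^F)$. So at small level $W\otimes F$ gives the first homology of an abelian scheme. The adjoint representation of $G^F$ is a summand of $\End_\Q(W\otimes F)$, and the first part follows.

For the second part we may assume that $G^\ad$ is $\Q$-simple. If $G^\sco=SL_2$ we use the universal elliptic curve. Otherwise the boundary of the minimal compactification of $S_\Gamma$ is empty or of codimension at least $2$. (See \cite{bb}.) By hypothesis, all representations of $G^\ad_\C$ give generically geometric local systems.

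Let $V$ be a minuscule representation of $G^\sco_\C$. Its weights have multiplicity one, so $V\otimes V^\vee$ is a multiplicity free representation of $G^\ad_\C$. As $\Gamma$ is Zariski dense in $G^\sco$, the local system $\bV_\Gamma$ is admissible. By lemma \ref{higher} it is generically geometric. The sum of the adjoint representation and all the minuscule ones is faithful. So $\bV_\Gamma$ is generically geometric for every $V$.

Now fix $V$ and $s\in X^+$. By real approximation there is $g\in G^\sco(\Q)$ such that $\bV_\Gamma$ is geometric near the image of $gs$. Set $\Gamma'=\Gamma\cap g^{-1}\Gamma g$. The pullbacks of $\bV_\Gamma$ along the two finite \'etale maps $S_{\Gamma'}\to S_\Gamma$ induced by $1$ and $g$ are isomorphic. So $\bV_\Gamma$ is also geometric near the image of $s$. This proves the second part.

In the third part the case of products is clear. If $F\otimes F'=\prod F_i$, then $(G^F)^{F'}=\prod G^{F_i}$, so $(G^F,X^F)$ is geometric. If $(H,Y)$ is a subdatum, the adjoint local system of $H^F$ is a summand of the pullback of that of $G^F$. The latter is geometric everywhere by the second part, so its pullback is geometric.
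\end{proof}

\section{Construction of the motives}\label{construction}

\subsection{A cocycle}

Suppose that $(G,X)$ is geometric and that $s,t\in X^+$. Let $\gamma$ be the image in $S_\Gamma$ of a path from $t$ to $s$. For $V\in\Rep(G^\sco)$, the points $s$ and $t$ identify the two fibres of $\bV_\Gamma$ with $V$. By theorem \ref{geom} and lemma \ref{paths}, the maps $\gamma^a$ form a tensor automorphism of the forgetful functor. They therefore define a morphism of $\Q$-schemes
\[ c(s,t):\cG\longrightarrow G^\sco. \]
It is independent of $\Gamma$, and of the path because $X^+$ is simply connected. Lemma \ref{paths} gives the following properties, in which products are taken pointwise.
\begin{enumerate}[(a)]
\item $c(s,t)c(t,u)=c(s,u)$.
\item Let $(H,Y)$ be a second geometric datum. If $\phi:H^\sco\to G^\sco$ is a homomorphism and $\phi:Y^+\to X^+$ is an equivariant holomorphic map, then $c(\phi(s),\phi(t))=\phi\circ c(s,t)$.
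\item If $(G,X)$ is cuspidal, the image of $c(s,t)(h(z))$ in $G(\R)$ is $h_s(z)h_t(z)^{-1}$.
\end{enumerate}

\begin{lem}\label{special}
If $s,t\in X^+$ are special, then $c(s,t)$ factors through $\cG\to\cS$.
\end{lem}

\begin{proof}
Choose maximal $\Q$-tori $T$ and $T'$ of $G^\sco$ whose images in $G^\ad$ receive $h_t$ and $h_s$ respectively. They are compact over $\R$, so every complex conjugation acts on their characters by $-1$. Hence both split over one CM field $L$. Let $F$ be its maximal totally real subfield and put $H=G^\sco_F$. Then $T_F$ and $T'_F$ are adapted.

The map $G^\sco\to\Res_{F/\Q}H=(G^F)^\sco$ is injective. So by (b) we may work in the component $D$ of $X^F$ which contains $X^+$.

Take $T_i$ and $M_i$ as in lemma \ref{chain}. The compact maximal torus $T_i(F\otimes\R)$ has a fixed point $t_i$ in $D$. It has only one, because its fixed locus is connected and it has no invariants in the tangent space. As $h_{t_i}$ centralizes this torus, $t_i$ is special. We have $t_0=t$ and $t_r=s$. By (a) it is enough to treat $c(t_i,t_{i-1})$.

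Let $D_i$ be the orbit of $t_{i-1}$ under the identity component of $M_i(F\otimes\R)$. Since $h_{t_{i-1}}$ factors through the image of $\Res_{F/\Q}M_i$, this is a hermitian symmetric subdomain of $D$. The compact connected group $T_i(F\otimes\R)$ preserves $D_i$, and so fixes a point of it. Thus $t_i\in D_i$. If $D_i$ is a point we are done.

Otherwise $D_i$ is a component of a simple Shimura datum of type $A_1$ for $\Res_{F/\Q}M_i^\ad$. By proposition 2.3.10 of \cite{del79}, this is the adjoint of a datum of Hodge type whose derived group is the simply connected group $\Res_{F/\Q}M_i^\der$. So some faithful representation $W$ of the latter group gives the first homology of an abelian scheme over an arithmetic quotient of $D_i$. The fibres at $t_{i-1}$ and $t_i$ have complex multiplication.

By part (3) of lemma \ref{paths}, the cocycle for $D_i$ acts on $W$ as the ratio of the actions of $\cG$ on these two fibres. Both actions factor through $\cS$. Now apply (b) to $D_i\subset D$.
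\end{proof}

From now on $(G,X)$ will be cuspidal and geometric, and we regard $c(s,t)$ as taking values in $G$.

\begin{cor}\label{indep}
If $s,t\in X^+$ are special, then $c(s,t)=\rho_s\rho_t^{-1}$.
\end{cor}

\begin{proof}
Both sides are $\Q$-morphisms $\cS\to G$, and by (c) they agree on $h(\bS(\R))$.
\end{proof}

\subsection{The homomorphisms $\rho_s$}

\begin{proof}[Proof of theorem \ref{rho}]
Every component of $\Sh_U(G,X)$ contains a special point. So uniqueness follows from part (2) of lemma \ref{deform}, applied to the identity map of $\bV_U$.

For $s\in X$ choose a special point $t$ in the same component, and define a morphism of schemes
\[ \rho_s=c(s,t)\rho_t:\cG\longrightarrow G. \]
By corollary \ref{indep} and (a), it is independent of $t$ and has its previous meaning when $s$ is special. By (c) we have $\rho_s\circ h=h_s$. Property (b) gives assertion (1). In particular $\rho_{qs}=q\rho_sq^{-1}$ for $q\in G(\Q)$.

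So for $x\in\Sh_U(G,X)$ and $a\in\cG(R)$ we get an automorphism $\rho_x(a)$ of the fibre of $\bV_U\otimes R$ at $x$. The local system $\bV_U$ is geometric, because each component of $\Sh_U(G,X)$ has a finite \'etale cover $S_\Gamma$ on which it becomes $\bV_\Gamma$. By (a), for any path $\gamma$ from $x$ to $y$ we have
\begin{equation}\label{transport}
\gamma^a=\rho_y(a)\circ\gamma\circ\rho_x(a)^{-1}.
\end{equation}

We must show that the $\rho_x$ are homomorphisms and that they make $\bV_U$ a family. Let $S'\to\Sh_U(G,X)$ be smooth, with $S'$ connected, and suppose that the pullback $\bV$ of $\bV_U$ is a summand of a basic family $\bH$. Such $S'$ cover $\Sh_U(G,X)$. Special points are dense, so we may choose $t\in S'$ above a special point.

For $u\in S'$ let $\bT_u\subset\Hom(\bH_t,\bH_u)$ be the span of the parallel transports along paths in $S'$. Because $\bH$ is semisimple, the density theorem identifies $\bT_u$ with the space of maps commuting with all endomorphisms of the local system $\bH$. By (\ref{commute}) it is stable under $\cG$. So the $\bT_u$ form a family of motives $\bT$.

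Give $\bV_t$ the action $\rho_t$, and regard it as a constant family. Evaluation is a surjection of local systems
\[ e:\bT\otimes\bV_t\longrightarrow\bV. \]
For a path $\gamma$ from $t$ to $u$ and $v\in\bV_t$, equation (\ref{transport}) gives
\[ e(a(\gamma\otimes v))=\gamma^a\rho_t(a)v=\rho_u(a)\gamma v=\rho_u(a)e(\gamma\otimes v). \]
Hence the kernel of $e_u$ is stable under $\cG$, and $\rho_u$ is the induced action on the quotient. This shows that $\bV_U$ is a family of motives. Taking $V$ faithful, it also shows that each $\rho_s$ is a homomorphism.

To finish (2), let $H$ be the Mumford--Tate group of $h_s$. The image of $\rho_s$ contains $H$, because $\rho_s\circ h=h_s$. On the other hand $H$ defines a subdatum containing $s$, which is cuspidal and, by theorem \ref{geom}, geometric. So by (1) the image lies in $H$.

For (3), the homology of the universal abelian scheme is a second structure of family on some $\bV_U$, with $V$ faithful. It agrees with ours at special points, and so everywhere by lemma \ref{deform}.
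\end{proof}

\begin{proof}[Proof of corollary \ref{serre}]
Let $(G,X)$ be the datum of Hodge type defined by $A$, and let $s\in X$ be the corresponding point. Choose a special point $t$ in the same component, and a maximal torus $T\subset G^\ad$ receiving $h_t$. Put $G_1=G^\sco\rtimes T$, where $T$ acts by conjugation.

The derived group of $G_1$ is $G^\sco$. Its centre is the kernel of the multiplication map $G_1\to G^\ad$. This is isomorphic to the preimage of $T$ in $G^\sco$, and so is compact over $\R$. Thus the conjugacy class $X_1$ of $h_t:\bS\to T_\R\subset G_{1,\R}$ defines a cuspidal datum of pre-abelian type.

Choose $s_1\in X_1$ with the same image as $s$ in the adjoint datum. By theorem \ref{rho} the homomorphism $\rho_{s_1}$ lifts $\cG\to G^\ad$, and its image is connected and reductive. The image surjects onto $G^\ad$, so its derived group is $G^\sco$.
\end{proof}

\section{Moduli and Galois conjugation}\label{galois}

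\subsection{Complex points}

\begin{proof}[Proof of theorem \ref{moduli}]
For the first part, any finite set of generators of $\cM$ lies in the image of a single $M_s$, for a product datum. On the category they generate, $\cG$ acts through the Mumford--Tate group of $h_s$. So Hodge classes there are $\cG$-invariant.

By the first part a functor of type $X$ is isomorphic to some $M_s$. A level structure on $M_s$ is an element of $G(\A^\infty)$. An isomorphism $M_s\to M_{s'}$ is an element of $G(\Q)$ taking $s$ to $s'$. This gives the second part.

In the third part, the underlying variations of Hodge structure and the level structure define a holomorphic period map $S\to\Sh_U(G,X)$, which is algebraic. They also define an isomorphism of variations of Hodge structure from $\mathbb M(V)$ to the pullback of $\bV_U$. By the first part this is $\cG$-equivariant at $s_0$, and by lemma \ref{deform} it is so everywhere. The map is unique by the second part.

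We turn to the fourth part. Fix $U$, $V$ and $\sigma\in\Aut(\C/E)$. The canonical model identifies $\sigma\Sh_U(G,X)$ with $\Sh_U(G,X)$. So by lemma \ref{deform} we have two families of motives, $\sigma\bV_U$ and $\bV_U$, on this variety. The $U$-torsor $\Sh(G,X)$ is defined over $E$, and this gives an isomorphism of local systems
\[ \phi:(\sigma\bV_U)\otimes\A^\infty\longrightarrow\bV_U\otimes\A^\infty. \]
It carries $\sigma\eta_x$ to $\eta_{\sigma x}$ for all $x\in\Sh(G,X)(\C)$, and it is compatible with maps and tensor products in $V$. So what we must prove is that $\phi$ comes from a morphism of families.

Suppose first that $\sigma$ fixes the reflex field $E(t)$ of a subdatum $(T,\{t\})$ with $T$ a torus. By section \ref{motives} and the definition of the canonical model, $\phi$ comes from a morphism of motives at the image of $\sigma[t,1]$. As the action of $G(\A^\infty)$ is defined over $E$, the same holds at the image of $\sigma[t,g]$ for every $g$. These points meet every component of $\Sh_U(G,X)$, because $G(\Q)$ acts transitively on $\pi_0(X)$.

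Thus on each component $\phi$ respects the rational structures at one point. Being horizontal, it respects them everywhere. It is also $\cG$-equivariant at that point, so by lemma \ref{deform} it is a morphism of families.

The set of $\sigma$ for which the fourth part holds is a group. We have shown that it contains every $\Aut(\C/E(t))$. Choose one such $t$, and let $E'$ be the Galois closure of $E(t)/E$. By theorem 5.1 of \cite{del71b} there is a second point $t'$ with $E(t')$ linearly disjoint from $E'$ over $E$. Then $\Aut(\C/E(t'))$ surjects onto $\Gal(E'/E)$, while $\Aut(\C/E(t))$ contains $\Aut(\C/E')$. So these two groups generate $\Aut(\C/E)$.
\end{proof}

\subsection{Points over number fields}

\begin{lem}\label{barq}
If $M\in\Mot(\C)$ satisfies $\sigma M\cong M$ for all $\sigma\in\Aut(\C/\barQ)$, then $M$ comes from $\Mot(\barQ)$.
\end{lem}

\begin{proof}
By spreading out, $M$ embeds in a fibre $\bH_b$ of a basic family, where the family and its connected base $B$ are defined over $\barQ$ and $b$ is generic over $\barQ$. The generic points form one orbit of $\Aut(\C/\barQ)$, so $M$ embeds in the fibre at each of them. We may therefore suppose that $b$ is also Hodge generic for $\Hom(M,\bH)$.

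The embedding is then a Hodge class with finite monodromy orbit. So it extends to an embedding of local systems over a connected finite \'etale cover of $B$. By lemma \ref{deform} the motive $M$ embeds in every fibre of $\bH$, and in particular in a fibre over $B(\barQ)$. The lemma follows, as $\Mot(\barQ)\to\Mot(\C)$ is a fully faithful functor of semisimple categories.
\end{proof}

\begin{proof}[Proof of corollary \ref{fm}]
Let $M$ be the fibre of the family $\bV_U$ at $x$. For each $\sigma\in\Aut(\C/K)$ we have constructed an isomorphism $u_\sigma:\sigma M\to M$, whose adelic realization is the action of $\sigma$ on the stalk. By lemma \ref{barq} the motive $M$ has a model $M_1$ over some number field $K_1\supset K$. We may assume that all its endomorphisms are defined over $K_1$.

The adelic realization is faithful, so the $u_\sigma$ define a descent datum on $M_{1,\barQ}$ for $\Gal(\barQ/K)$. On $\Gal(\barQ/K_1)$ it differs from the descent datum given by $M_1$ by a homomorphism to $\Aut(M)$. This homomorphism is continuous for the $\ell$-adic topology, for any prime $\ell$. Its image is compact and countable, and hence finite. So after enlarging $K_1$ the two descent data agree on $\Gal(\barQ/K_1)$. Finite Galois descent now gives the required motive over $K$.
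\end{proof}

\begin{thebibliography}{99}

\bibitem{andre} Y. Andr\'e, {\em Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996), 5--49.

\bibitem{agkrrv} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, {\em The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem{bb} W. Baily and A. Borel, {\em Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem{borel} A. Borel, {\em Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem{borovoi} M. Borovoi, {\em Langlands' conjecture concerning conjugation of connected Shimura varieties}, Selecta Math. Soviet. 3 (1983/84), 3--39.

\bibitem{del71a} P. Deligne, {\em Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

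\bibitem{del71b} P. Deligne, {\em Travaux de Shimura}, S\'eminaire Bourbaki 389, Lecture Notes in Math. 244, Springer, 1971.

\bibitem{del79} P. Deligne, {\em Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2, AMS, 1979.

\bibitem{del82} P. Deligne, {\em Motifs et groupe de Taniyama}, in Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982.

\bibitem{faerg} J. F{\ae}rgeman, {\em Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem{fgv} E. Frenkel, D. Gaitsgory and K. Vilonen, {\em On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002), 367--417.

\bibitem{fl} R. Friedman and R. Laza, {\em Semialgebraic horizontal subvarieties of Calabi--Yau type}, Duke Math. J. 162 (2013), 2077--2148.

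\bibitem{gaits} D. Gaitsgory, {\em Outline of the proof of the geometric Langlands conjecture for $GL_2$}, Ast\'erisque 370 (2015), 1--112.

\bibitem{glc} D. Gaitsgory and S. Raskin, {\em Proof of the geometric Langlands conjecture I}, arXiv:2405.03599, and its sequels II--V, written in part with D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F{\ae}rgeman, K. Lin and N. Rozenblyum.

\bibitem{gm} M. Goresky and R. MacPherson, {\em Stratified Morse theory}, Springer, 1988.

\bibitem{gross} B. Gross, {\em A remark on tube domains}, Math. Res. Lett. 1 (1994), 1--9.

\bibitem{lang} R. Langlands, {\em Automorphic representations, Shimura varieties, and motives. Ein M\"archen}, Proc. Sympos. Pure Math. 33, part 2, AMS, 1979.

\bibitem{my} K. Madapusi and A. Youcis, {\em On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.

\bibitem{milne83} J. Milne, {\em The action of an automorphism of $\C$ on a Shimura variety and its special points}, in Arithmetic and geometry I, Progr. Math. 35, Birkh\"auser, 1983.

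\bibitem{milne94} J. Milne, {\em Shimura varieties and motives}, Proc. Sympos. Pure Math. 55, part 2, AMS, 1994.

\bibitem{milne13} J. Milne, {\em Shimura varieties and moduli}, in Handbook of moduli II, International Press, 2013; arXiv:1105.0887.

\bibitem{pat1} S. Patrikis, {\em Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019); arXiv:1207.6724.

\bibitem{pat2} S. Patrikis, {\em Generalized Kuga--Satake theory and rigid local systems, II: rigid Hecke eigensheaves}, Algebra Number Theory 10 (2016); arXiv:1407.1941.

\bibitem{schmid} W. Schmid, {\em Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem{st} J. Sempliner and R. Taylor, {\em Cocycles for Kottwitz cohomology}, arXiv preprint, July 2024.

\bibitem{serre} J.-P. Serre, {\em Propri\'et\'es conjecturales des groupes de Galois motiviques et des repr\'esentations $\ell$-adiques}, Proc. Sympos. Pure Math. 55, part 1, AMS, 1994.

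\bibitem{simpson} C. Simpson, {\em Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992), 5--95.

\end{thebibliography}

\end{document}
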